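\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\length}{length}

\begin{document}

\title[Positive topological entropy for generic magnetic flows]
{Positive topological entropy for $C^\infty$-generic magnetic flows in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed Riemannian manifold with $H^2(M,\R)\neq0$, and fix a positive energy. We prove that the magnetic flow has positive topological entropy on that energy level for a $C^\infty$-open and dense set of closed 2-forms. On oriented surfaces the same holds among exact forms. On every closed manifold of dimension at least two, we show that a $C^\infty$-generic magnetic flow, exact or not, has a horseshoe on a given level below Ma\~n\'e's critical value. On such a level, generically, each hyperbolic closed orbit of Morse index other than $1$ and $2$ has a transversal homoclinic orbit. Only the 2-form is perturbed. The proofs replace Franks' lemma and dominated splittings by Morse theory on the loop space.
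\end{abstract}

\maketitle

\section{Introduction and statements}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq2$, and let $\Omega$ be a smooth closed 2-form on $M$. The \emph{Lorentz force} is the bundle map $Y$ given by $g(Yu,v)=\Omega(u,v)$. The \emph{$\Omega$-magnetic geodesics} are the solutions of
\[
\frac{D}{dt}\dot\gamma=Y(\dot\gamma).
\]
They have constant speed, so the \emph{magnetic flow} $\phi^\Omega_t$ that they define on $TM$ preserves each level $T^cM=\{\frac12|v|^2=c\}$, $c>0$. We write $h_{top}(\Omega,c)$ for its topological entropy on $T^cM$. The metric is fixed throughout. For a linear subspace $V\subset H^2(M,\R)$, let $\m Z_V$ be the space of closed 2-forms with class in $V$, with the $C^\infty$-topology. Thus $\m Z_0$ is the space of exact forms.

\emph{Ma\~n\'e's critical value} of the universal covering is
\[
c_u(\Omega)=\inf_\theta\ \sup\tfrac12|\theta|^2\in[0,\infty],
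\]
where $\theta$ runs over the primitives of the lift of $\Omega$, and $\inf\emptyset=\infty$. By \cite{BP}, $c<c_u(\Omega)$ if and only if some smooth disc $D$ in $M$ satisfies
\begin{equation}\label{disc}
\sqrt{2c}\,\length(\partial D)<\int_D\Omega .
\end{equation}

We ask whether $h_{top}(\Omega,c)>0$ for a typical $\Omega$. Miranda \cite{Mi} studied this question on surfaces, following the work of Contreras and Paternain \cite{CP} on geodesic flows. He obtained positive entropy by a $C^\infty$-small exact perturbation if the level has a non-hyperbolic closed orbit, and by a $C^1$-small one if it has infinitely many closed orbits. He also treated exact forms at high energy, in the $C^1$-topology on the sphere and in the $C^\infty$-topology on the torus. The method has been carried to higher dimensions for metrics \cite{Co10}, magnetic fields \cite{AC} and potentials \cite{CMP}. When all closed orbits are hyperbolic, it needs infinitely many of them, and the perturbation of the vector field is small only in the $C^1$-topology.

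In the $C^\infty$-topology, positive entropy is generic for convex two-spheres \cite{KW} and for Reeb flows in dimension three \cite{CDHR}. Those proofs use surfaces of section, and magnetic levels need not be of contact type. Contreras and Mazzucchelli \cite{CM} create homoclinic orbits by $C^\infty$-small perturbations in any dimension, for closed geodesics that are minimal in the sense of Aubry--Mather theory. Below $c_u$, one closed orbit is known to exist on almost every level \cite{Co06,Me,AB}, and infinitely many for exact forms on surfaces \cite{AMMP}.

Our first theorem has no hypothesis on the dimension, the energy or the closed orbits.

\begin{thm}\label{T-entropy}
Let $c>0$ and let $V\subset H^2(M,\R)$ be a non-zero subspace. Then $\{\Omega\in\m Z_V:\ h_{top}(\Omega,c)>0\}$ contains a $C^\infty$-open and dense subset of $\m Z_V$. If $M$ is an oriented surface, this holds also for $V=0$.
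\end{thm}

It follows from two results on homoclinic orbits, valid under the condition
\begin{equation}\label{star}\tag{$*$}
c<c_u(\Omega),\quad\text{or the Hurewicz map }\pi_2(M)\to H_2(M,\Z)\text{ is non-zero.}
\end{equation}
This condition is open in $\Omega$. It holds for small $c$ whenever $\Omega\neq0$. It holds for all $c$ if $\Omega$ is not exact and $\pi_1(M)$ is amenable, because then $c_u(\Omega)=\infty$ \cite[Corollary 5.4]{Pa}.

\begin{thm}\label{T-horse}
Suppose that $(\Omega,c)$ satisfies \eqref{star}. Then there are forms $\lambda\Omega+d\eta$, with $\lambda$ arbitrarily close to $1$ and $d\eta$ arbitrarily $C^\infty$-small, whose magnetic flow has a hyperbolic closed orbit in $T^cM$ with a transversal homoclinic orbit.
\end{thm}

The \emph{index} of a closed orbit is its Morse index for the action at fixed energy (see section \ref{S-prel}).

\begin{thm}\label{T-homo}
Suppose that $(\Omega,c)$ satisfies \eqref{star}. Let $\gamma$ be a prime hyperbolic closed orbit in $T^cM$ such that $\ind\gamma\notin\{1,2\}$ or $[\gamma]\neq0$ in $H_1(M,\R)$. Then there are forms $\lambda\Omega+d\eta$, with $\lambda$ arbitrarily close to $1$ and $d\eta$ arbitrarily $C^\infty$-small, which coincide with $\Omega$ near $\gamma$ and for which $\gamma$ has a transversal homoclinic orbit.
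\end{thm}

The proof of theorem \ref{T-homo} is in section \ref{S-hyp}. Under \eqref{star}, every homology class of the loop space dies within a bounded interval of action (lemma \ref{L-vanish}). We apply this simultaneously to the action and to a perturbed action which penalizes the time spent away from $\gamma$. A high iterate of $\gamma$ must then be cancelled by another closed orbit which spends only a bounded time away from $\gamma$. A limit of such orbits is homoclinic. Sections \ref{S-nonhyp} and \ref{S-index} supply an orbit to which theorem \ref{T-homo} applies.

Several ideas come from earlier work. Comparing two nearby functionals to gain compactness is Struwe's monotonicity argument \cite{St}. A penalty vanishing on $\gamma$, followed by a limit of long orbits, is used in \cite{CM} for minimal $\gamma$. Ginzburg and G\"urel \cite{GG} played the iterates of a hyperbolic orbit against homological operations of bounded action. Lemma \ref{L-vanish} uses Bangert's device of moving one loop at a time \cite{Ba}, and twisted coefficients as in \cite{AFO}. Section \ref{S-index} is modelled on Hingston's use of $\Z/p$-symmetry for metrics whose closed geodesics are all hyperbolic \cite{Hi}.

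Here are two applications. Part (ii) of the first concerns Poincar\'e's question on the generic existence of homoclinic orbits, which for conservative diffeomorphisms was answered in the $C^1$-topology in \cite{Ta,Xi}.

\begin{cor}\label{C-generic}
Let $c>0$, let $V\subset H^2(M,\R)$ be any subspace, and let $\m S\subset\m Z_V$ be the open set where \eqref{star} holds.
\begin{itemize}
\item[(i)] On an open and dense subset of $\m S$, the flow has a horseshoe in $T^cM$, and the number of prime closed orbits grows at least exponentially with the period.
\item[(ii)] On a residual subset of $\m S$, every prime hyperbolic closed orbit in $T^cM$ of index other than $1$ and $2$ has a transversal homoclinic orbit.
\end{itemize}
\end{cor}

\begin{cor}\label{C-energies}
In each non-zero cohomology class, a $C^\infty$-generic form $\Omega$ satisfies $h_{top}(\Omega,c)>0$ for all $c$ in an open and dense subset of $(0,\infty)$.
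\end{cor}

Two cases are left open. For non-exact $\Omega$, the factor $\lambda$ slightly changes the cohomology class, or equivalently the energy; we do not keep both fixed. Also, for $n\geq3$ we do not treat exact forms when \eqref{star} fails, as it does at high energy on $S^n$.

\section{Preliminaries: the action functional}\label{S-prel}

The flow of $\Omega$ at speed $\rho$ is a constant time change of the flow of $\Omega/\rho$ at speed $1$, and $c_u(\Omega/\rho)=c_u(\Omega)/\rho^2$. So from now on $c=\frac12$, and orbits lie in the unit tangent bundle $SM$.

\subsection{Action and index}
Let $\Lambda=H^1(\R/\Z,M)$ and
\[
L(x)=\Big(\int_0^1|\dot x|^2dt\Big)^{1/2}\geq\length(x).
\]
We concatenate two loops with the same base point by giving them time intervals proportional to their values of $L$. This operation is continuous and $L(x*y)=L(x)+L(y)$ \cite[\S2]{GH}.

The 1-form $\xi\mapsto\int_0^1\Omega(\xi,\dot x)\,dt$ on $\Lambda$ is closed, and its periods are integrals of $\Omega$ over tori. We call $\Omega$ \emph{rational} if $[\Omega]\in H^2(M,\mathbb Q)$. In that case the periods form a discrete group. Given a rational form and a component of $\Lambda$, let $X$ be the smallest covering of the component on which this 1-form has a primitive $\Phi$. Points in one fibre are distinguished by the value of $\Phi$. Hence the rotation action of $S^1$ lifts to $X$, preserves $\Phi$, and has the same isotropy groups.

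The \emph{action} is $S=L-\Phi$. Its non-constant critical points are the lifts of the closed orbits in $SM$, prime or iterated, rescaled to period $1$. The Palais--Smale condition holds in the following form. If $dS(x_j)\to0$ and $L(x_j)$ stays between two positive constants, then a subsequence converges in $\Lambda$; this is \cite[Theorem 2.6]{AB} with period $T=L(x_j)$. If $S(x_j)$ is also bounded, a subsequence converges in $X$, because the periods are discrete.

The function $L-\length$ is non-negative and vanishes exactly on loops of constant speed. At a closed orbit its Hessian is positive definite on tangential fields modulo rotation. The function $\length-\Phi$ does not depend on the parametrization. So the Morse index $\ind\gamma$ of $S$ at a closed orbit $\gamma$ is the index of the second variation of $\length-\Phi$ on normal fields. This is a periodic Sturm--Liouville form whose monodromy is the linearized Poincar\'e map. It is defined for any closed $\Omega$.

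By Bott's theory \cite{Bo}, there is a function $I$ from the unit circle to the non-negative integers such that
\begin{equation}\label{bott}
\ind\gamma^k=\sum_{z^k=1}I(z).
\end{equation}
Off the spectrum of the linearized Poincar\'e map, $I$ is locally constant and stable under perturbation. At a simple eigenvalue it jumps by $\pm1$. In particular, if $\gamma$ is hyperbolic, then each $\gamma^k$ gives a non-degenerate critical circle and $\ind\gamma^k=k\ind\gamma$. We refer to \cite{Ch,Hi} for the deformation lemmas, critical groups and their equivariant versions.

\subsection{A vanishing lemma}
Assume \eqref{star}. If $c_u(\Omega)>\frac12$, put $m=1$ and $\omega=0$. Otherwise choose a sphere in $M$, an integer $m\geq2$ and a class $\omega\in H^2(M,\Z/m)$ which is non-zero on that sphere. Let $\F$ be an algebraically closed field whose characteristic does not divide $m$, and let $\zeta\in\F$ be a primitive $m$-th root of unity.

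All homology groups of subsets of $X$ have coefficients in the rank one local system over $\F$ whose monodromy along a closed path is $\zeta^{\langle\omega,\m T\rangle}$, where $\m T$ is the torus swept out in $M$. This system is trivial on constant loops and on each orbit of $S^1$. In particular it descends to Borel constructions.

\begin{lem}\label{L-vanish}
There are $\eps_0,C_0>0$ with the following property. Let $X$ and $\Phi$ be associated with a rational form $\Omega'$ such that $\|\Omega'-\Omega\|_{C^0}\leq\eps_0$. Let $S_0,\dots,S_r$ be functions on $X$ of the form
\[
S_i(x)=\rho_iL(x)-\Phi(x)-\int_x\alpha_i+\mathrm{const},\qquad|\rho_i-1|\leq\eps_0,\quad\|\alpha_i\|_{C^0}\leq\eps_0 ,
\]
where the $\alpha_i$ are 1-forms. Put $A_b=\{\max_iS_i<b\}$ and $B_a=\{S_0<a\}$. Then for all $a,b$ the inclusion induces the zero map
\[
H_*(A_b,A_b\cap B_a)\longrightarrow H_*(A_{b+C_0},A_{b+C_0}\cap B_{a+C_0}).
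\]
\end{lem}

\begin{proof}
Cover $M$ by finitely many small open balls. For each ball we choose loops $w_{y,\tau}$ based at $y$, depending continuously on $y$ in the closed ball and on $\tau\in[0,1]$, with $w_{y,0}$ constant.

If $c_u(\Omega)>\frac12$, take $D$ as in \eqref{disc}. Let $w_{y,1}$ go from $y$ to $\partial D$, run around it many times and return, with constant speed. Let the homotopy sweep out the same multiple of $D$. With enough turns, the integral of $\Omega$ over the homotopy exceeds $L(w_{y,1})+2$. If $c_u(\Omega)\leq\frac12$, let $w_{y,1}$ be constant, and let the homotopy sweep out the chosen sphere.

Let $W$ be an open subset of one of the balls, and restrict all sets to loops with $x(0)\in W$. Lift the homotopy $H_\tau(x)=x*w_{x(0),\tau}$ to $X$, starting at the identity. It preserves base points. The difference $S_i(H_\tau x)-S_i(x)$ depends only on $x(0)$ and $\tau$, and its absolute value is less than a constant $C$ that is uniform in the data.

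In the first case, $H_1$ lowers every $S_i$ by at least $1$ if $\eps_0$ is small. Apply the homotopy repeatedly. No $S_i$ ever rises by $C$ above its initial value, and $S_0$ tends uniformly to $-\infty$ on compact sets. So every relative cycle becomes a relative boundary after a shift by $C$.

In the second case, $H_1$ changes every $S_i$ by the same number, which is the integral of $\Omega'$ over the sphere up to sign. If this number is not zero, we may make it negative by reversing the homotopy, and we argue as before. If it is zero, then $H_1$ is the identity and the tracks of the homotopy have a constant monodromy $\zeta'\neq1$. The map $\iota_*$ induced by the shift by $C$ then satisfies $\iota_*=\zeta'\iota_*$, so it vanishes.

Finally, suppose that a shift by $C$ induces zero over $W$, $W'$ and $W\cap W'$. By the Mayer--Vietoris sequence, a shift by $2C$ induces zero over $W\cup W'$. Adding the balls one at a time proves the lemma.
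\end{proof}

\section{Magnetic flows with a non-hyperbolic closed orbit}\label{S-nonhyp}

We first find places where an orbit can be perturbed.

\begin{lem}\label{L-simple}
A prime closed magnetic geodesic $\gamma$ crosses some open set of $M$ exactly once in each period. If $\gamma$ is hyperbolic and $y$ is homoclinic to it, then $y$ crosses exactly once some open set disjoint from $\gamma$.
\end{lem}

\begin{proof}
Let $O=\dot\gamma(\R)\subset SM$. Suppose that $-O=O$. Then $\dot\gamma(r(t))=-\dot\gamma(t)$ for a smooth circle map $r$, and $\gamma\circ r=\gamma$ gives $r'=-1$. Such a map has a fixed point, which is absurd. So $-\dot\gamma(t)\notin O$ on some interval. On this interval any other branch through $\gamma(t)$ is not parallel to $\dot\gamma(t)$, so the multiple points are isolated. This proves the first claim.

The set $K=O\cup\dot y(\R)$ is compact, and $\dot y(\R)$ is an embedded line which is open in $K$. If $-\dot y(\R)\subset K$, then $-O\subset K$. The intersection of the circle $-O$ with $\dot y(\R)$ is then open and closed in $\dot y(\R)$. Whether it is empty or all of $\dot y(\R)$, we get $-O=O$, which is false. So $-\dot y(t)\notin K$ on some interval. There the intersections of $y$ with $\gamma$ are isolated. Only a compact part of $y$ comes near a point outside $\gamma$, so near such a point the self-intersections are isolated too.
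\end{proof}

The next lemma is a qualitative form of the Franks lemmas in \cite{Mi,AC}. We need no uniformity in the orbit.

\begin{lem}\label{L-linear}
Consider an embedded arc of a magnetic geodesic and a small neighborhood $W$ of an interior point. There is a finite-dimensional space of 1-forms $\alpha$ supported in $W$ such that the arc is an $(\Omega+d\alpha)$-magnetic geodesic, and such that the linearized Poincar\'e map along the arc, as a map from this space to the symplectic group, is a submersion at $\alpha=0$.
\end{lem}

\begin{proof}
Take coordinates $(s,x)\in\R\times\R^{n-1}$ in which the arc is $x=0$, and a local primitive $\theta$ of $\Omega$. Nearby orbits are the graphs $x(s)$ that are extremals of the Lagrangian $|(1,x')|-\theta(1,x')$, which is strictly convex in $x'$. Near the arc put
\[
\alpha=x^TA(s)x\,ds+x^TB(s)\,dx,
\]
where $A,B$ are matrices supported in a small interval, and cut off in $x$. Then $x=0$ is still an extremal. Identify the symplectic Lie algebra with the quadratic forms on the space of Jacobi fields $\xi(s)$. The first variation of the linearized map is then, up to sign, the form
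\[
\xi\longmapsto\int(\xi^TA\xi+\xi^TB\xi')\,ds .
\]
We must show that these span all quadratic forms. Suppose that a symmetric tensor $\sum c_j\,\xi_j\otimes\xi_j$ annihilates them. Then $\sum c_j\xi_j\xi_j^T=0$ and $\sum c_j\xi_j(\xi_j')^T=0$ on the interval. Differentiate the second identity. Since $\xi_j''$ is a fixed linear function of $(\xi_j,\xi_j')$, we obtain $\sum c_j\xi_j'(\xi_j')^T=0$. A Jacobi field is determined by $(\xi,\xi')$ at one point, so the tensor is zero.
\end{proof}

\begin{cor}\label{C-transv}
A homoclinic orbit of a hyperbolic closed orbit $\gamma$ can be made transversal by an arbitrarily $C^\infty$-small exact perturbation supported away from $\gamma$.
\end{cor}

\begin{proof}
Apply lemma \ref{L-linear} in the open set of lemma \ref{L-simple}. The tangent spaces of the unstable manifold before the arc and of the stable manifold after it do not change. In a cross section they are Lagrangian subspaces, and a generic symplectic map takes the first to a complement of the second.
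\end{proof}

\begin{prop}\label{P-nonhyp}
Suppose that $\Omega$ has a non-hyperbolic closed orbit in $SM$. Then an arbitrarily $C^\infty$-small exact perturbation of $\Omega$ has a prime hyperbolic closed orbit of index at least $3$.
\end{prop}

\begin{proof}
Fix an open neighborhood $\m U$ of $\Omega$ in its cohomology class. Call a prime closed orbit of a form in $\m U$ \emph{admissible} if it is non-hyperbolic or has index at least $3$. Choose an admissible $\gamma$ whose linearized Poincar\'e map has the least possible number $2r$ of eigenvalues on the unit circle, counted with multiplicity. We assume $r>0$ and derive a contradiction.

A symplectic matrix with spectrum on the unit circle is a limit of matrices conjugate to unitary ones. Indeed, write it as $P_se^N$ with $P_s$ semisimple and $N$ nilpotent, complete $N$ to an $\mathfrak{sl}_2$-triple $(N,H,N^-)$ commuting with $P_s$, and take $P_se^{N-\eps N^-}$. By lemmas \ref{L-simple} and \ref{L-linear}, we may therefore assume that the $2r$ eigenvalues are simple, lie on the unit circle, and are not roots of unity. Let $e^{\pm2\pi i\vartheta}$ be one pair, and let $\Pi$ be its invariant plane.

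The function $I$ in \eqref{bott} jumps at $e^{2\pi i\vartheta}$, so it is positive on an arc. Hence $\ind\gamma^q\geq3$ for all large $q$, uniformly under small perturbations. Take a large prime $q$. Lemma \ref{L-linear} gives a smooth path $\Omega_\tau$ in $\m U$, with $\tau$ near $0$, which keeps $\gamma$ and changes the linearized map only by replacing $\vartheta$ with $j/q+\tau$, for some $j$ prime to $q$. Let $f_\tau$ be the $q$-th power of the Poincar\'e map, in Darboux coordinates on a section away from the perturbation.

Since $-1$ is not an eigenvalue of $df_0(0)$, there are generating functions $G_\tau$ with
\[
f_\tau(z)-z=J\nabla G_\tau\big(\tfrac12(z+f_\tau(z))\big).
\]
The kernel of the Hessian of $G_0$ at $0$ is $\Pi$. Lyapunov--Schmidt reduction gives functions $\varphi_\tau$ on a disc in $\Pi$ whose critical points correspond to the fixed points of $f_\tau$ near $0$. At these points the Hessian determinant of $\varphi_\tau$ equals $\det(df_\tau-\mathrm{Id})$ times a non-zero factor of constant sign. The origin is a non-degenerate minimum for one sign of $\tau$, and a non-degenerate maximum for the other.

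Let $z\neq0$ be a fixed point of $f_\tau$, with $z$ and $\tau$ small. Since $q$ is prime, $z$ gives a prime closed orbit near $\gamma^q$. Its index is at least $3$, by lower semicontinuity. It has two eigenvalues $\nu^{\pm1}$ near $1$, and at most $2r-2$ others on the unit circle. If $\nu$ were real, we could arrange $\nu\neq1$ by lemma \ref{L-linear}, and this would contradict the choice of $r$. So $\nu$ is not real, $|\nu|=1$, and $(\nu-1)(\nu^{-1}-1)>0$. This is the same sign as at the origin for $\tau\neq0$. Therefore all critical points of $\varphi_\tau$ near $0$, except the origin for $\tau=0$, are non-degenerate extrema.

Choose a small circle about $0$ free of critical points of $\varphi_0$, and let $D$ be the degree of $\nabla\varphi_0$ on it. For small $\tau\neq0$, the function $\varphi_\tau$ has exactly $D$ critical points inside. The non-zero critical points of $\varphi_0$ persist, so they are finite in number, and we may shrink the circle to exclude them. An isolated critical point in the plane has degree at most $1$. Thus the origin is the only critical point of $\varphi_\tau$ inside the circle for all small $\tau$. Its critical groups are then independent of $\tau$ \cite{Ch}. This is impossible, since it changes from a minimum to a maximum.
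\end{proof}

\section{Magnetic flows with a hyperbolic closed orbit}\label{S-hyp}

Let $\gamma$ be as in theorem \ref{T-homo}. Denote its length by $\ell$, its image by $\Gamma\subset M$ and its orbit by $O\subset SM$. The curve may have self-intersections and self-tangencies.

\subsection{The perturbation}

\begin{lem}\label{L-prim}
Every closed 2-form is exact near $\Gamma$. Moreover, there is a 1-form $\eta_0$ on $M$ with $|\eta_0|\leq\frac14$ everywhere and $d\eta_0=\Omega$ near $\Gamma$.
\end{lem}

\begin{proof}
The set $\Gamma$ is a finite union of closed arcs, so it has covering dimension one and its second \v Cech cohomology vanishes. This is the first claim. For the second, it suffices to approximate any 1-form, uniformly at the points of $\Gamma$, by forms that are closed near $\Gamma$. We then subtract such an approximation from a primitive of $\Omega$ and cut off.

Using a generic embedding of $M$ in Euclidean space, write the 1-form as a finite sum of terms $a\,db$ such that $b\circ\gamma$ is a Morse function. The level sets of $b$ in $\Gamma$ are finite. So each real number lies in an open interval $J$ such that $\Gamma\cap b^{-1}(\overline J)$ is covered by finitely many disjoint balls, on each of which $a$ is almost constant. Choose a smooth function $a_J$ which is locally constant near this set and close to $a$ on it. Let $\{\psi_J\}$ be a partition of unity on $b(\Gamma)$ subordinate to finitely many of these intervals. Then $\sum_Ja_J\,\psi_J(b)\,db$ is closed near $\Gamma$ and close to $a\,db$ on $\Gamma$.
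\end{proof}

\begin{lem}\label{L-forms}
Let $\kappa=\ell-\int_\gamma\eta_0>0$. There are a 1-form $\beta$, closed near $\Gamma$ and with $\int_\gamma\beta=1$, and a $C^\infty$-neighborhood $\m V$ of $\Omega$ among closed forms, with the following property. Put
\[
\eta=\eta_0+\kappa\beta,\qquad F(x)=L(x)-\int_x\eta .
\]
Let $\Omega_j\in\m V$ be equal to $\Omega$ along $\Gamma$ and converge to $\Omega_\infty\in\m V$. Suppose that $\Omega_j$ has a closed orbit $y_j$ which is not an iterate of $\gamma$, that $\length(y_j)\to\infty$, and that $F(y_j)$ is bounded above. Then $\gamma$ has a homoclinic orbit for $\Omega_\infty$.
\end{lem}

\begin{proof}
In the open set of lemma \ref{L-simple}, take coordinates $(s,x)$ with $\gamma(s)=(s,0)$. Put
\[
\beta=\psi(s)\chi(x/w)\,ds.
\]
Here $\psi\geq0$ has small support and integral $1$, the function $0\leq\chi\leq1$ has compact support and equals $1$ near $0$, and the small width $w$ will be chosen below. The form $\beta$ is bounded independently of $w$. For an orbit segment $y$ we write $F(y)=\int(1-\eta(\dot y))\,dt$. Below, ``orbit'' means an orbit of a form in $\m V$ that equals $\Omega$ along $\Gamma$.

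\emph{Segments near $O$.} Take a cross section to $O$ away from the support of $\beta$. By hyperbolicity, we can choose $\m V$ and a small compact neighborhood $U$ of $O$ with two properties. First, an orbit which stays in $U$ for all positive (negative) times is asymptotic to $O$ in the future (past). Second, the successive intersections $z_1,\dots,z_J$ of an orbit segment in $U$ with the section satisfy
\[
\operatorname{dist}(z_i,O)\leq C'(\nu^{i}+\nu^{J-i}),
\]
with uniform constants $C'$ and $\nu<1$.

Between $z_i$ and $z_{i+1}$ the segment makes a single passage near the support of $\beta$, with $s$ increasing, so $\int\beta\leq1$. On the same piece, $\int(1-\eta_0(\dot y))\,dt$ differs from $\kappa$ by at most a uniform constant times $\operatorname{dist}(z_i,O)$. These errors have bounded sum, and the two end pieces have bounded duration. Hence there is $C_1>0$, independent of $w$, such that
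\begin{equation}\label{near}
F(y)\geq-C_1\qquad\text{for every orbit segment in }U.
\end{equation}

\emph{Segments away from $O$.} Choose an open neighborhood $U_1$ of $O$ so small that every orbit needs time at least $\max(1,4C_1)$ to go from $\overline U_1$ to the complement of $U$, forwards or backwards. We claim that, for small $w$, every segment $y$ of the flow of $\Omega$ which has duration $1$ and avoids $U_1$ satisfies
\begin{equation}\label{thin}
\kappa\int\max(\beta(\dot y),0)\,dt<\tfrac18 .
\end{equation}
Otherwise let $w\to0$ and take a limit of segments violating \eqref{thin}. By Fatou's lemma, the limit lies on the arc $x=0$, with $\dot s>0$, for a set of times of positive measure. At a non-isolated point of this set its velocity belongs to $O$. This is impossible, since the limit avoids $U_1$.

Fix such a $w$. By compactness, we may shrink $\m V$ so that \eqref{thin} holds for all the flows considered. Then a segment of duration $T\geq1$ which avoids $U_1$ satisfies
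\begin{equation}\label{far}
F(y)\geq\tfrac34T-\tfrac18(T+1)\geq\tfrac12T .
\end{equation}

\emph{The limit.} The orbit $y_j$ is not contained in $U$, because it is not an iterate of $\gamma$. By \eqref{far} it meets $U_1$ for large $j$. Consider the maximal time intervals during which it stays in $U$, and keep those in which it meets $\overline U_1$. In each of them, call the part between the first and last visits to $\overline U_1$ a \emph{stay}. Call the intervals between consecutive stays \emph{excursions}.

There are as many stays as excursions. Each excursion avoids $U_1$, leaves $U$, and lasts at least $\max(1,4C_1)$. By \eqref{near} and \eqref{far}, $F(y_j)$ is at least one quarter of the total duration of the excursions. So this duration and the number of excursions are bounded.

Pass to a subsequence in which the number of stays is constant and the duration of each stay converges in $[0,\infty]$. At least one limit is infinite. Take the origin of time at the end of such a stay. The next stay with infinite limit, which may be the same one, begins after a bounded time. So a limit orbit, for $\Omega_\infty$, lies in $U$ for all negative times and all large positive times. It is not contained in the interior of $U$. It is therefore homoclinic to $O$.
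\end{proof}

\subsection{Long closed orbits}
Note that $d\eta=\Omega$ near $\Gamma$ and $\int_\gamma\eta=\ell$. Let $\eps_0,C_0$ be as in lemma \ref{L-vanish}. Take $\eps>0$ such that $\eps$, $\eps\|\eta\|_{C^0}$ and $\eps\|\beta\|_{C^0}$ are at most $\eps_0$. Put $R=C_0+3$ and $C=2R/\eps$.

\begin{prop}\label{P-long}
Let $\Omega'$ be rational and equal to $\Omega$ near $\Gamma$, with $\|\Omega'-\Omega\|_{C^0}\leq\eps_0$. Let $k>C+1$ be odd. Then, for some $t\in[0,\eps]$ and $t'\in[-\eps,\eps]$, the form
\begin{equation}\label{family}
\frac{\Omega'+t\,d\eta-t'\,d\beta}{1+t}
\end{equation}
has a closed orbit $y$, not an iterate of $\gamma$, with $F(y)\leq C$ and $|\int_y\beta-k|\leq C$.
\end{prop}

\begin{proof}
Suppose not. We use $\F=\mathbb C$. Let $X$ be the covering, associated with $\Omega'$, of the component of $\gamma^k$. Normalize $S$ to vanish on one lift $\m C_0$ of the critical circle of $\gamma^k$. With $N(x)=\int_x\beta$, put
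\[
S_0=S,\qquad S_1=S+\eps F,\qquad S_2=S+\eps(N-k),\qquad S_3=S-\eps(N-k),
\]
and $\widehat S=\max_iS_i$. Lemma \ref{L-vanish} applies to $A_b=\{\widehat S<b\}$ and $B_a=\{S<a\}$. We will find a homology class that contradicts it.

\emph{Step 1: compactness.} On $Q=\{S\geq-R,\ \widehat S\leq R\}$ we have $F\leq C$ and $|N-k|\leq C$. Since $F\geq\frac34L-\kappa N$, the function $L$ is bounded on $Q$. Since $N\geq1$, it is also bounded away from zero. Finally $|S|\leq R$ on $Q$.

A convex combination of the $S_i$ has the form $S+tF+t'(N-k)$, with $t\in[0,\eps]$ and $|t'|\leq\eps$. Up to a constant, this is $1+t$ times the action of \eqref{family}. By assumption, its critical points in $Q$ are lifts of iterates $\gamma^j$ with $|j-k|\leq C$. These form finitely many circles, which are non-degenerate for $S$. Near each circle the functions $N$ and $\Phi-\int\eta$ are constant. So there $dS_1=(1+\eps)dS$ and $dS_2=dS_3=dS$.

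By the Palais--Smale condition, the convex hull of the gradients $\nabla S_i$ stays at positive distance from zero on $Q$, outside any neighborhood of the circles. The shortest vector $v$ of this hull satisfies $\langle v,\nabla S_i\rangle\geq|v|^2$ for all $i$. With a partition of unity we obtain a bounded, locally Lipschitz vector field on $X$ with three properties. No $S_i$ increases along it. It equals $-\nabla S$ near the circles. On $Q$, outside any neighborhood of the circles, it decreases $S$ at a definite rate.

\emph{Step 2: Morse theory.} Choose $a\in(-R,-R+1)$ and $b\in(0,1)$, and put $a'=a+C_0<0$ and $b'=b+C_0<R$. We may assume that these four numbers are not values of $S$ or $\widehat S$ on the circles. Let $(A,B)$ be either $(A_b,B_a)$ or $(A_{b'},B_{a'})$.

The set $A$ is forward invariant under the flow of step 1, and $A\setminus B\subset Q$. So the usual deformation arguments apply to $S$ on $A$. Filter the pair $(A,A\cap B)$ by the sets $A\cap B_s$. Its homology changes only at the levels of the circles contained in $A$, and the relative homology across such a level is the sum of their critical groups. The critical groups of a lift of $\gamma^j$ lie in degrees $j\ind\gamma$ and $j\ind\gamma+1$.

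Put $\mu=k\ind\gamma$. If $\ind\gamma\geq3$, only circles with $j=k$ contribute in degrees $\mu-1,\mu,\mu+1$. If $[\gamma]\neq0$, only $j=k$ occurs in $X$. The negative bundle of a circle with $j=k$ is orientable, because its isotropy group has odd order. If $\ind\gamma=0$, all negative bundles have rank zero. In every case, a circle that contributes in these three degrees contributes exactly one generator in degree $\mu$ and one in degree $\mu+1$.

\emph{Step 3: a class that survives.} Nothing contributes in degree $\mu-1$. Hence every generator of degree $\mu$, at a level $s$, extends to a class in $H_\mu(A\cap B_{s+\delta},A\cap B)$ for small $\delta>0$.

All our sets are $S^1$-invariant, so the rotation of cycles defines a natural operator $\Delta:H_\mu\to H_{\mu+1}$. On the critical groups of $\gamma^j$ it takes the generator of degree $\mu$ to $\pm j$ times the generator of degree $\mu+1$. Thus the generators of degree $\mu+1$ extend too, and their images under the connecting homomorphisms vanish. It follows that passing a critical level is injective on $H_\mu$.

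On $\m C_0$ we have $S=\widehat S=0$. Extend its generator of degree $\mu$ to a class $e\in H_\mu(A_b\cap B_\delta,A_b\cap B_a)$. The image of $e$ in $H_\mu(A_{b'}\cap B_\delta,A_{b'}\cap B_{a'})$ is not zero, because it still restricts to the generator at $\m C_0$. By injectivity, the image of $e$ in $H_\mu(A_{b'},A_{b'}\cap B_{a'})$ is not zero. But this image comes from $H_\mu(A_b,A_b\cap B_a)$, which contradicts lemma \ref{L-vanish}.
\end{proof}

\subsection{Proof of theorem \ref{T-homo}}
By lemma \ref{L-prim}, each class in $H^2(M,\R)$ has a representative that vanishes near $\Gamma$. So there are rational forms $\Omega'_j\to\Omega$ equal to $\Omega$ near $\Gamma$. Take $\eps$ so small that the forms \eqref{family} belong to $\m V$ whenever $\Omega'$ is close to $\Omega$. These forms are equal to $\Omega$ near $\Gamma$.

Apply proposition \ref{P-long} to $\Omega'_j$ and odd integers $k_j\to\infty$. We get closed orbits $y_j$ with $F(y_j)\leq C$. Their lengths tend to infinity, because $\int_{y_j}\beta\geq k_j-C$. Along a subsequence the parameters converge to some $(t,t')$. By lemma \ref{L-forms}, $\gamma$ has a homoclinic orbit for $(\Omega+t\,d\eta-t'\,d\beta)/(1+t)$. Corollary \ref{C-transv} makes it transversal. Since $\eta$ and $\beta$ do not depend on $\eps$, the perturbation is as small as we wish. \qed

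\section{Closed orbits of large index}\label{S-index}

\begin{prop}\label{P-index}
Assume \eqref{star}. Let $p$ be a prime larger than $n$ and $m$, and let $\delta_0>0$. Then, for some $\rho\in[1,1+\delta_0]$, the form $\Omega/\rho$ has a prime closed orbit in $SM$ which is non-hyperbolic or has index $0$, $p$ or $2p$.
\end{prop}

\subsection{An operation in equivariant homology}
Let $\F$ have characteristic $p$. Let $q\in\{1,2\}$ be congruent to $n+1$ modulo $2$, and put $d=qp$. Write $h_*$ for $S^1$-equivariant Borel homology, and $\Fix$ for the set of points fixed by $\Z/p\subset S^1$. For an invariant set $Y$ there is a natural map
\[
\Fix Y\times B(\Z/p)\longrightarrow Y\times_{S^1}ES^1 .
\]
Taking the product with a generator of $H_{q(p-1)}(B(\Z/p),\F)$, we get homomorphisms
\[
P_l:H_l(\Fix Y,\Fix Y')\longrightarrow h_{l+q(p-1)}(Y,Y')
\]
for invariant pairs. They are natural and commute with connecting homomorphisms. The targets of $P_q$ and $P_{q-1}$ have degrees $d$ and $d-1$.

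\begin{lem}\label{L-local}
Let $\m C$ be the critical circle of the $k$-th iterate of a prime hyperbolic orbit of index $i\notin\{0,p,2p\}$, and let $E\to\m C$ be its negative bundle. For the pair $(E,E\setminus\m C)$, the map $P_q$ is surjective and $P_{q-1}$ is injective.
\end{lem}

\begin{proof}
The Borel construction of $\m C$ is $B(\Z/k)$. By the Thom isomorphism, $h_j(E,E\setminus\m C)$ is $H_{j-ki}(B(\Z/k))$, with coefficients twisted by the orientation of $E$. If $p\nmid k$, there are no fixed points, and this homology is concentrated in degree $ki$. Here $ki\neq qp$, since $i\notin\{p,2p\}$. So both claims hold.

Let $p\mid k$. The fixed subbundle $E_0$ has rank $\nu=ki/p\geq1$, the index of the $(k/p)$-th iterate. The source of $P_l$ vanishes unless $l\in\{\nu,\nu+1\}$. If $\nu>q$, then the source of $P_{q-1}$ and the target of $P_q$ are zero. So assume $\nu\leq q$, which gives $q\in\{\nu,\nu+1\}$. It suffices to show that $P_\nu$ and $P_{\nu+1}$ are isomorphisms.

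Since $p$ is odd, the fibre of $E/E_0$ is a sum of $\nu(p-1)/2$ complex characters of $\Z/k$, each non-trivial on $\Z/p$. In particular $E$ is orientable if and only if $E_0$ is. If neither is, all the groups vanish. Suppose that both are.

The cohomology $H^*(B(\Z/k),\F)$ has the basis $v^eu^j$, with $e\in\{0,1\}$ and $j\geq0$. Here $u$ comes from the generator of $H^2(BS^1)$, and $v$ has degree one. The Euler class of $E/E_0$ is a non-zero multiple of $u^{\nu(p-1)/2}$. Under the map $\m C\times B(\Z/p)\to B(\Z/k)$, the class $u$ pulls back to a generator of $H^2(B(\Z/p))$. The class $v$ is non-zero on the factor $\m C$, because $\pi_1(\m C)\to\Z/k$ is onto.

Now multiply the Thom class of $E$ by $v^eu^{(q-\nu)(p-1)/2}$ and pull it back to $E_0\times B(\Z/p)$. The result is a non-zero multiple of the Thom class of $E_0$ times $v^eu^{q(p-1)/2}$. So this class is non-zero on the image of $P_{\nu+e}$. The source and target of $P_{\nu+e}$ are one-dimensional, and the lemma follows.
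\end{proof}

\subsection{Proof of proposition \ref{P-index}}
We may assume that $M$ is oriented. Indeed, \eqref{star} passes to the orientation covering with the same $m$, and a prime orbit there covers a prime orbit of $M$ once or twice. We may also assume $\delta_0\leq\eps_0$. Put $K=(2+dC_0)/\delta_0$.

It is enough to prove the conclusion for each rational $\Omega'$ close to $\Omega$, with an orbit of length at most $K+2$. To see this, let $\Omega'\to\Omega$. A subsequence of these orbits converges to an iterate of a prime orbit $\gamma$ of some $\Omega/\rho$. If $\gamma$ is hyperbolic, they are eventually its continuations, so they are hyperbolic and have the same index as $\gamma$.

Fix such an $\Omega'$, and let $X$ cover the contractible loops. Identify $M$ with one lift of the constant loops, and normalize $\Phi$ to vanish on it. Put
\[
S_\rho=\rho L-\Phi,\qquad X_\rho^s=\{S_\rho<s\}.
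\]
The non-constant critical points of $S_\rho$ are the closed orbits of $\Omega'/\rho$.

For small $r$, each component $Z$ of $\{L<r\}$ contains one lift of the constant loops, on which $S_\rho$ equals a period $\pi_Z$. Distinct components have distinct $\pi_Z$. A short loop bounds a disc of area $O(L^2)$, so
\begin{equation}\label{short}
\tfrac12\rho L\leq S_\rho-\pi_Z\leq2\rho L\qquad\text{on }\overline Z .
\end{equation}

\emph{Step 1: a minimax value.} For an invariant set $Y\supset X_\rho^0\cup M$, let $G_\rho(Y)$ be the cokernel of
\[
P_{q-1}:H_{q-1}(\Fix Y,\Fix X_\rho^0)\longrightarrow h_{d-1}(Y,X_\rho^0).
\]
The number $d-1-n$ is even and non-negative. Let $z\in h_{d-1}(M)=H_{d-1}(M\times BS^1)$ be the product of $[M]$ with a generator of that degree. Define
\[
\sigma(\rho)=\inf\{s>0:\ z=0\text{ in }G_\rho(X_\rho^s)\}.
\]
We claim that $0<\sigma(\rho)\leq1+dC_0$.

Let $Z$ be the component containing $M$. For small $s>0$, \eqref{short} shows that $Z\cap X_\rho^s$ is open and closed in $X_\rho^s$ and disjoint from $X^0_\rho$. The center of mass is an invariant map from this set to $M$. The induced map to $H_*(M\times BS^1)$ fixes $z$, and sends the image of $P_{q-1}$ into $H_{q-1}(M)\otimes H_*(BS^1)$. Since $q-1<n$, we get $\sigma(\rho)>0$.

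For the upper bound, use the Gysin sequence $H_j\to h_j\to h_{j-2}$ and lemma \ref{L-vanish} with the single function $S_\rho$. By induction on $j$, shifting both levels by $(j+1)C_0$ kills $h_j(X^b_\rho,X^a_\rho)$. Take $j=d-1$, $a=-dC_0$ and $b=1$. This proves the claim.

\emph{Step 2: a bound on the length.} The sets $X_\rho^s$ decrease with $\rho$, so $\sigma$ is non-decreasing. Hence there is $\rho\in(1,1+\delta_0)$ where $\sigma$ is differentiable and $\sigma'(\rho)<K$. Fix this $\rho$ and write $\sigma=\sigma(\rho)$. Homology has compact supports, so
\begin{equation}\label{alive}
z\neq0\quad\text{in }G_\rho(X_\rho^\sigma).
\end{equation}
For small $\delta>0$ we have $\sigma(\rho+\delta)<\sigma+K\delta$. Since $S_{\rho+\delta}=S_\rho+\delta L$,
\[
X_{\rho+\delta}^{\sigma+K\delta}\subset Y_\delta:=X_\rho^{\sigma-\delta}\cup\{S_\rho<\sigma+K\delta,\ L<K+1\}.
\]
Therefore $z=0$ in $G_\rho(Y_\delta)$.

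The periods are discrete. So, for small $r$ and $\delta$, the strip $\{\sigma\leq S_\rho<\sigma+K\delta\}$ can meet $\{L<r\}$ only in a component $Z$ with $\pi_Z=\sigma$. By \eqref{short}, the set $Z\cap X_\rho^{\sigma+K\delta}$ is then open and closed in $X_\rho^{\sigma+K\delta}$ and disjoint from $X_\rho^\sigma$. Removing it from $Y_\delta$ does not affect the vanishing of $z$. On the rest of the strip, $L\geq r$.

\emph{Step 3: the critical level.} Suppose that every prime closed orbit of $\Omega'/\rho$ of length at most $K+2$ is hyperbolic and has index outside $\{0,p,2p\}$. The Palais--Smale condition holds on the part of the strip where $r\leq L\leq K+2$. For small $\delta$, the critical set there is a finite union $\m C$ of non-degenerate circles at level $\sigma$, possibly empty.

Outside small neighborhoods of these circles the gradient is bounded below. So a gradient line in this part of the strip has length $O(\delta)$ outside the neighborhoods, and it meets at most one of them. In particular, a line starting in $Y_\delta$ keeps $L<K+2$ until it reaches the level $\sigma$. The negative gradient flow therefore deforms $Y_\delta$ equivariantly into $Y=X_\rho^\sigma\cup\m C$, and $z=0$ in $G_\rho(Y)$.

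By the equivariant Morse lemma and lemma \ref{L-local}, $P_q$ is surjective and $P_{q-1}$ is injective for the pair $(Y,X_\rho^\sigma)$. Write $z=P_{q-1}\alpha$ in $h_{d-1}(Y,X_\rho^0)$. The class $z$ vanishes relative to $X^\sigma_\rho$. By injectivity, $\alpha$ comes from a class $\alpha'\in H_{q-1}(\Fix X_\rho^\sigma,\Fix X_\rho^0)$. Then, in $h_{d-1}(X_\rho^\sigma,X_\rho^0)$, the difference $z-P_{q-1}\alpha'$ is the boundary of an element of $h_d(Y,X_\rho^\sigma)$. By surjectivity this element is $P_q\alpha''$ for some $\alpha''$. Thus $z=P_{q-1}(\alpha'+\partial\alpha'')$, which contradicts \eqref{alive}. \qed

\subsection{Proof of theorem \ref{T-horse}}
By proposition \ref{P-index}, after multiplying $\Omega$ by a number close to $1$, there is a prime closed orbit which is non-hyperbolic, or hyperbolic of index other than $1$ and $2$. Proposition \ref{P-nonhyp} reduces the first case to the second. Condition \eqref{star} is open, so theorem \ref{T-homo} applies. \qed

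\subsection{Proof of theorem \ref{T-entropy}}
Let $\m U\subset\m Z_V$ be open and non-empty. We must find a non-empty open subset on which the entropy is positive. A transversal homoclinic orbit persists under perturbation and gives a horseshoe. So, by theorem \ref{T-horse}, we are done if \eqref{star} holds somewhere in $\m U$. If $c_u(\Omega)=\frac12$, then $\lambda\Omega$ satisfies \eqref{star} for $\lambda>1$. We may therefore assume that $c_u<\frac12$ on $\m U$ and that the Hurewicz map is zero.

Suppose that $\pi_1(M)$ has exponential growth. Then the entropy is positive on all of $\m U$, by the following known argument (cf.\ \cite[Proposition 5.4]{BP}). On the universal covering take a primitive $\theta$ with $|\theta|\leq r<1$. The minimizers of the complete Finsler metric $|v|-\theta(v)$, parametrized with unit speed, are magnetic geodesics. So two points at distance $D$ are joined by a magnetic geodesic of length at most $\frac{1+r}{1-r}D$. Join a point to its exponentially many translates within distance $D$. Exponentially many of these curves have almost the same length, and their initial vectors form a separated set for the flow. Hence the entropy is positive.

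If $V\neq0$, then $\m U$ contains a non-exact form with $c_u<\infty$. By \cite[Corollary 5.4]{Pa}, $\pi_1(M)$ is not amenable, so it has exponential growth. If $V=0$ and $M$ is an oriented surface, only the torus remains. There $c_u$ is the strict critical value, and \cite[Appendix A]{Mi} shows that above this value an exact form can be $C^\infty$-approximated by exact forms with positive entropy. For a non-singular flow in dimension three, positive entropy gives a transversal homoclinic orbit \cite{Ka}, so it persists. \qed

\subsection{Proof of the corollaries}
Part (i) of corollary \ref{C-generic} follows from theorem \ref{T-horse} and the persistence of horseshoes. For (ii), note that hyperbolic orbits continue locally with constant index, and that $\m Z_V\times SM$ is second countable. So there are countably many open sets $\m U_j\subset\m S$, each with a continuous family of hyperbolic orbits $\gamma_j(\Omega)$, which account for all the orbits in the statement. By theorem \ref{T-homo}, the set of $\Omega\in\m U_j$ for which $\gamma_j(\Omega)$ has no transversal homoclinic orbit is nowhere dense. The union of these sets is meagre.

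For corollary \ref{C-energies}, let $V$ be the line spanned by the given class, and let $\m O\subset\m Z_V$ be the open and dense set of theorem \ref{T-entropy} for $c=\frac12$. The map $(\Omega,\rho)\mapsto\Omega/\rho$, with $\Omega$ in the class and $\rho>0$, is a homeomorphism onto an open subset of $\m Z_V$. So, for each open interval $J\subset(0,\infty)$, the forms $\Omega$ such that $\Omega/\rho\in\m O$ for some $\rho\in J$ are open and dense in the class. Intersect these sets over all intervals with rational ends. \qed

\end{document}
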